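\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\PF}{\mathrm{PF}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[Injections of normal subgroups of $\Out(F_n)$]{Injections of the Torelli group and other normal subgroups of $\Out(F_n)$ into $\Out(F_m)$}
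\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 6$ and arbitrary $m$, every injective homomorphism from the Torelli subgroup of $\Out(F_n)$ into $\Out(F_m)$ is shown to come from an isomorphism of $F_m$ onto a finite index subgroup of $F_n$.
The same holds for finite index subgroups of any normal subgroup having a non-trivial element supported on a free factor of rank at most $n/3$.
It follows that a term of the Andreadakis--Johnson filtration embeds in the Torelli group of no other rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ denote the free group of rank $n$, and let $\gamma_cF_n$ be the terms of its lower central series, with $\gamma_1F_n=F_n$.
For $c\geq 1$, we define $\cA_n(c)$ as the kernel of the map $\Out(F_n)\to \Out(F_n/\gamma_{c+1}F_n)$.
These groups form the {\it Andreadakis--Johnson filtration} of $\Out(F_n)$.
Its first term is the {\it Torelli group} $\IA_n$, and its second term is the counterpart of the Johnson kernel of a surface.

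For most surfaces, an injection from a finite index subgroup of the Johnson kernel into the Torelli group is a conjugation, by work of Brendle--Margalit \cite{bm} and Kida \cite{kida}.
For free groups of rank $n\geq 4$, Farb--Handel \cite{fh} prove that any injection from a finite index subgroup of $\Out(F_n)$ into $\Out(F_n)$ is a conjugation.
Following work of Horbez--Wade \cite{hw} on commensurators, Hensel--Horbez--Wade \cite{hhw} extend this to twist-rich subgroups, among which are the groups $\cA_n(c)$.
In these theorems, the source and the target have the same rank.

Bridson--Vogtmann \cite[Question 20]{bv-survey} raise the problem of embeddings between different ranks.
Finite covers of graphs give examples \cite{bp}, \cite{bv}.
Obstructions are found in \cite{bv} and by Kielak \cite{kielak}, who shows that for $n\geq 6$ and $n\neq m<\binom{n}{2}$, any homomorphism $\Out(F_n)\to \Out(F_m)$ has finite image.
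Those obstructions come from finite subgroups, and so give no information on the torsion-free groups $\cA_n(c)$.

Our purpose is to describe the injections of $\cA_n(c)$, and of much smaller normal subgroups, into $\Out(F_m)$ with no bound on $m$.
Let $\Gamma$ be a subgroup of $\Out(F_n)$.
We say that a homomorphism $f\colon \Gamma \to \Out(F_m)$ is {\it induced by a covering} if there is an isomorphism $\iota$ from $F_m$ onto a finite index subgroup $H$ of $F_n$ such that each $\gamma \in \Gamma$ has a representative $\alpha \in \Aut(F_n)$ with $\alpha(H)=H$ and with $\iota^{-1}\alpha \iota$ representing $f(\gamma)$.
This forces the equality $m-1=[F_n:H](n-1)$.
For $k<n$, a {\it transvection of rank at most $k$} is the outer class of an automorphism which, for some basis $x_1,\ldots, x_n$, fixes $x_1,\ldots, x_{n-1}$ and sends $x_n$ to $bx_n$, where $1\neq b\in \langle x_1,\ldots, x_k\rangle$.

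\begin{thm}\label{thm-main}
Let $k\geq 2$ and $n\geq 3k$.
Let $N$ be a normal subgroup of $\Out(F_n)$ containing a transvection of rank at most $k$, and let $\Gamma$ be a subgroup of $\Out(F_n)$ with $[N:\Gamma \cap N]<\infty$.
Then for any $m$, any injective homomorphism $f\colon \Gamma \to \Out(F_m)$ is induced by a covering.
\end{thm}

With $k=2$ and $n\geq 6$, we may take for $N$ any $\cA_n(c)$, any term of the lower central or derived series of $\IA_n$, or the normal closure of any non-zero power of a Nielsen automorphism.
The case $k=2$, $m=n$ is contained in \cite{hhw}.
The hypothesis on $N$ also holds if $N$ contains the class of some $\alpha \neq 1$ {\it supported on} a free factor $B$ of rank $k$, that is, preserving $B$ and fixing a complementary factor pointwise.
Indeed, for $a\in B$ with $\alpha(a)\neq a$, the commutator of $\alpha$ with a transvection by $a$ is a transvection of rank at most $k$.
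The hypothesis is thus parallel to the small support condition under which Brendle--Margalit \cite{bm-normal} compute automorphisms of normal subgroups of mapping class groups.
Subgroups of finite index in $\Out(F_n)$ satisfy it too, but our concern is with infinite index.
The proof uses neither torsion nor any finiteness or fixed point property of $\Gamma$.

When the target is a Torelli group, no proper covering survives.
This gives a free group version of the theorem in \cite{kida}, valid for all target ranks at once.

\begin{thm}\label{thm-torelli}
Let $n\geq 6$ and $c\geq 1$, and let $\Gamma$ be a finite index subgroup of $\cA_n(c)$.
If $f\colon \Gamma \to \IA_m$ is an injective homomorphism, then $m=n$ and $f$ is the conjugation by an element of $\Out(F_n)$.
\end{thm}

\begin{cor}\label{cor-main}
Let $N$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item For $m\geq 2$, some finite index subgroup of $N$ embeds in $\Out(F_m)$ if and only if $n-1$ divides $m-1$.
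\item No finite index subgroup of $N$ embeds in $\Aut(F_m)$ for any $m$.
In particular, the map $\Aut(F_n)\to \Out(F_n)$ has no section over such a subgroup.
\item Every finite index subgroup of $N$ is co-Hopfian.
\end{enumerate}
\end{cor}

Section \ref{sec-pre} collects terminology and the results we quote, and Section \ref{sec-str} outlines the argument.
Sections \ref{sec-count} and \ref{sec-tree} concern commuting subgroups of $\Out(F_m)$.
Theorem \ref{thm-main} is proved in Sections \ref{sec-image}--\ref{sec-cayley}, and its consequences in Section \ref{sec-app}.


\section{Preliminaries}\label{sec-pre}

\subsection{Terminology}

We put $G=F_m$ with $m\geq 2$, and write $\ad_g(x)=gxg^{-1}$.
For a subgroup $V$ of $G$, we denote by $\partial V$ its limit set in the Gromov boundary $\partial G$.
A {\it lift} of a homomorphism $\rho \colon L\to \Out(G)$ is a homomorphism $L\to \Aut(G)$ projecting to $\rho$.
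We use without comment that roots in $G$ are unique and that non-abelian subgroups of $G$ have trivial centralizer.
In particular, two representatives of an outer class that agree on a non-abelian subgroup are equal.

We put $q=(6m)!$, and keep this number fixed in inductions on the rank.
For a group $L$, let $L^q$ be the subgroup generated by all $q$-th powers.
It acts trivially on any $L$-set with at most $6m$ elements.
We define characteristic subgroups by
\[L^{(0)}=L,\qquad L^{(r+1)}=[(L^{(r)})^q, (L^{(r)})^q].\]
They are compatible with inclusions, surjections, finite products and increasing unions.

A homomorphism $j\colon L\to G$ is {\it large} if its image is non-abelian.
The restriction of $j$ to $L^{(1)}$ is large if $j$ is large, and is trivial otherwise.
If large homomorphisms $j$, $j'$ agree on $L^{(r)}$, then $j=j'$, since $j(a)^{-1}j'(a)$ centralizes $j(L^{(r)})$ for each $a\in L$.
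We therefore identify a large homomorphism with its restrictions to the groups $L^{(r)}$.
The group $G$ acts freely on the set of large homomorphisms by $j\mapsto \ad_g\circ j$.

\subsection{Free splittings}

A {\it free splitting} of $G$ is a simplicial tree $S$ with a minimal action of $G$ without inversions and with trivial edge stabilizers.
We allow $S$ to be a point or to have vertices of valence two.
If it has no such vertex, then it has at most $3m-3$ orbits of edges.
The stabilizer of a vertex $v$ is denoted by $G_v$.
The stabilizer of a line is trivial or is generated by a translation.
An automorphism $\Phi$ of $G$ {\it preserves} $S$ if there is an automorphism of $S$, also written $\Phi$, with $\Phi(gp)=\Phi(g)\Phi(p)$ for $g\in G$ and $p\in S$.
It is then unique.

Fix a vertex $o$.
For an oriented edge $e$, let $U_e\subset \partial G$ be the set of accumulation points of those $g\in G$ for which $e$ points toward $go$.
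We recall some standard properties.
The set $U_e$ is non-empty and clopen, and reversing $e$ gives its complement.
For each vertex $v$, the space $\partial G$ is the disjoint union of $\partial G_v$ and the sets $U_e$ for $e$ with origin $v$.
The points lying in no $\partial G_v$ correspond to the ends of $S$, and the sets $U_e$ along a ray form a neighborhood basis of the corresponding point.
The sets $U_e$ determine $S$ up to subdivision.

Two subsets $U$, $U'$ of $\partial G$ are {\it nested} if one of $U$, $U^c$ is disjoint from one of $U'$, $(U')^c$.

\subsection{Growth and fixed points}

An element of $\Out(G)$ is {\it UPG} if it grows polynomially and is unipotent on $H_1(G;\Z)$.
Let $\cL(\phi)$ be the set of laminations which are attracting for $\phi \in \Out(G)$ or for $\phi^{-1}$.
We quote four results.

\begin{enumerate}
\item[(F1)] The set $\cL(\phi)$ is natural under conjugation, is unchanged by passing to non-zero powers, and is empty exactly when $\phi$ grows polynomially.
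For $\Lambda \in \cL(\phi)$, there is a homomorphism $\PF_\Lambda$ from the stabilizer of $\Lambda$ to $\Z$ such that $\PF_\Lambda(\psi)\neq 0$ if and only if $\Lambda \in \cL(\psi)$ \cite[Section 3.1 and Corollary 3.3.1]{bfh1}.
We have $|\cL(\phi)|\leq 2m$ \cite{levitt}.

\item[(F2)] A polynomially growing element acting trivially on $H_1(G;\Z/3)$ is UPG \cite[Corollary 5.7.6]{bfh1}.

\item[(F3)] A finitely generated group of UPG elements preserves a free splitting with exactly one orbit of edges, and preserves each orbit of oriented edges \cite[Theorems 1.1 and 5.1]{bfh2}.
The vertex groups of this splitting are non-trivial proper free factors, on which the induced outer automorphisms are again UPG.

\item[(F4)] Let $\Phi \in \Aut(G)$.
The fixed subgroup $\Fix \Phi$ is finitely generated \cite{gersten}.
A fixed point $P\in \partial G$ of $\Phi$ is called {\it singular} if $P\in \partial \Fix \Phi$.
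A non-singular one is either {\it attracting}, meaning that $\Phi^i\to P$ uniformly near $P$ as $i\to \infty$, or {\it repelling}, meaning that it is attracting for $\Phi^{-1}$ \cite[Proposition I.1]{gjll}.
\end{enumerate}

The three types in (F4) exclude each other.
The type of $P$ is unchanged if $\Phi$ is restricted to an invariant finitely generated subgroup $V$ with $P\in \partial V$, because $\partial V\cap \partial \Fix \Phi =\partial(V\cap \Fix \Phi)$.
It is also unchanged if $\Phi$ is replaced by $\Phi^p$ with $p>0$, because $\Phi$ has finite order on $\Fix \Phi^p$.


\section{Strategy}\label{sec-str}

The plan has parallels in \cite{kida}.
There a curve may be sent to a pair of curves.
An Euler characteristic count limits the possible images, and inclusions between local configurations, built from the sharing pairs of \cite{bm}, are forced to be equalities.
Here a one-edge splitting is sent to a splitting with many edges, and the local configuration is the triple of splittings involved in a Nielsen move.
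The idea of recognizing a splitting by commuting free groups of twists is taken from \cite{hw} and \cite{hhw}, where it is credited to Bridson.

\medskip

\noindent {\bf Step 1.} A Nielsen move exhibits one group of transvections as the diagonal in the product of two others.
We introduce three counts for subgroups of $\Out(G)$, each bounded in terms of the Euler characteristic of $G$, which can only grow on passing to a diagonal.
A sequence of Nielsen moves that closes up modulo $N$ turns these inequalities into equalities.
It follows that $f$ sends groups of transvections to groups of twists of free splittings.

\medskip

\noindent {\bf Step 2.} The splitting obtained from the transvections $t\mapsto bt$ might depend on the free factor in which $b$ ranges.
In Section \ref{sec-indep}, we show that it does not.

\medskip

\noindent {\bf Step 3.} The splittings attached to the elements of a basis of $F_n$ have a common refinement.
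Counting valences in Section \ref{sec-cayley}, we identify it with the Cayley tree of $F_n$.
The action of $G$ on this tree gives $\iota$.

\begin{rem}
The inequality $n\geq 3k$ provides two free factors of rank $k$ for Step 2, and a third for closing up the Nielsen moves.
We do not know the optimal bound.
\end{rem}


\section{An Euler characteristic count}\label{sec-count}

For $\Phi \in \Aut(G)$, let $w(\Phi)$ be the sum of $\rk \Fix \Phi$ and the number of $\Fix \Phi$-orbits of attracting points.
Two automorphisms are {\it similar} if they are conjugate by an inner automorphism.
Inequalities of the following kind are known (see \cite{gjll} and \cite{jwz}).
We give a proof of the form we need.

\begin{lem}\label{lem-index}
Let $\phi \in \Out(G)$ be UPG.
Each representative $\Phi$ of $\phi$ satisfies $w(\Phi)\geq 1$, and so has a non-repelling fixed point in $\partial G$.
The sum of $w(\Phi)-1$ over pairwise non-similar representatives is at most $m-1$.
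\end{lem}

\begin{proof}
We use induction on $m$.
Let $S$ be given by (F3).
If $\Phi$ is hyperbolic on $S$, then its only fixed points in $\partial G$ are the ends of its axis, and $\Fix \Phi$ preserves this axis.
Either $\Fix \Phi$ is infinite cyclic and both ends are singular, or it is trivial and exactly one end is attracting.
Thus $w(\Phi)=1$.

Suppose that $\Phi$ has a non-empty fixed subtree $\Sigma$.
If $e$ and $ge$ are edges of $\Sigma$, then $g\in \Fix \Phi$.
Hence $\Sigma/\Fix \Phi$ has $\epsilon \leq 1$ edges, and all ends of $\Sigma$ are singular.
Each attracting point therefore lies in $\partial G_v$ for a unique $v\in \Sigma$, and
\[w(\Phi)-1=\epsilon +\sum_{v\in \Sigma/\Fix \Phi}\bigl(w(\Phi|G_v)-1\bigr).\]
Terms with $G_v$ cyclic vanish, and the others are non-negative by induction.
Only one similarity class has $\epsilon =1$.
Pairs $(\Phi, v)$ that are not conjugate under $G$ give non-similar automorphisms of the non-abelian vertex groups.
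By induction, the total is at most $1+\sum_{v\in S/G}(\rk G_v-1)=m-1$.
\end{proof}

\begin{lem}\label{lem-singular}
Let $M$ be a finitely generated subgroup of $\Aut(G)$ whose outer classes are UPG.
If $M$ fixes $P\in \partial G$, then $P$ is singular for each $\Psi \in [M, M]$.
\end{lem}

\begin{proof}
Let $S$ be given by (F3).
If $P\in \partial G_v$, then we restrict to $G_v$ and use induction on the rank, the case of rank one being clear.
Otherwise $P$ is an end of $S$, and $\Psi$ fixes a ray toward it.
This ray contains an edge $e$ and infinitely many translates $g_ie$.
The elements $g_i$ lie in $\Fix \Psi$ and converge to $P$.
\end{proof}

Let $\phi$ be UPG.
We define $\cR(\phi)$ as the set of $G$-orbits of points $P\in \partial G$ with the following property: some representative $\Phi$ of a positive power of $\phi$ has $P$ as an attracting point and has another non-repelling fixed point.
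Such a $\Phi$ satisfies $w(\Phi)\geq 2$, and hence $w(\Phi)\leq 2(w(\Phi)-1)$.
The property passes to positive powers of $\Phi$, so Lemma \ref{lem-index} gives $|\cR(\phi)|\leq 2m-2$.
These orbits are the eigenrays in the theory of Feighn--Handel, and the next proposition is close in spirit to their study of abelian subgroups \cite{fh-abelian}.

\begin{prop}\label{prop-add}
Let $\rho_1, \rho_2\colon K\to \Out(G)$ be homomorphisms with commuting images.
For $b\in K$, put $\phi=\rho_1(b)$ and $\psi=\rho_2(b)$.
\begin{enumerate}
\item If $b\in K^{(1)}$, then $|\cL(\phi \psi)|\geq |\cL(\phi)|+|\cL(\psi)|$.
\item If $\rho_1(K)\rho_2(K)$ consists of UPG elements and $b\in K^{(2)}$, then $|\cR(\phi \psi)|\geq |\cR(\phi)|+|\cR(\psi)|$.
\end{enumerate}
\end{prop}

\begin{proof}
By symmetry, it suffices in each case to show that the set for $\phi$ is contained in that for $\phi \psi$ and is disjoint from that for $\psi$.

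Each $\Lambda \in \cL(\phi)$ is fixed by $\rho_2(K^q)$ and by $\phi^q$.
Since $b\in [K^q, K^q]$, we have $\PF_\Lambda(\psi)=0$ and $\PF_\Lambda((\phi \psi)^q)\neq 0$.
This proves (1).

Let $\Phi$ represent $\phi^p$ with $p>0$, and suppose that it has an attracting point $P$ and a non-repelling fixed point $Q\neq P$.
The stabilizer of $P$ in $G$ is trivial, since otherwise $\Phi$ would fix its generator and $P$ would be singular.
As $\rho_2(K^q)$ acts trivially on $\cR(\phi)$, there is a unique lift $\lambda$ of $\rho_2|K^q$ fixing $P$.
Its values commute with $\Phi$, because the commutators are inner and fix $P$.
Put $\Psi=\lambda(b)$.
By Lemma \ref{lem-singular}, $P$ is singular for $\Psi$.
The only representative of $\psi^i$ fixing $P$ is $\Psi^i$, so the orbit of $P$ is not in $\cR(\psi)$.
The automorphism $\Phi \Psi^p$ preserves $\Fix \Psi$ and agrees with $\Phi$ there, so $P$ is attracting for $\Phi \Psi^p$.

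It remains to find a second non-repelling point.
If $\Fix \Phi$ is trivial, then $Q$ is one of at most $m$ attracting points of $\Phi$.
It is thus fixed by $\lambda((K^{(1)})^q)$, and the argument just given shows that $Q$ is attracting for $\Phi \Psi^p$.
If $\Fix \Phi$ is non-trivial, then $\Phi \Psi^p$ restricts to a polynomially growing automorphism of it.
By (F2) and Lemma \ref{lem-index}, or trivially in rank one, a positive power of $\Phi \Psi^p$ has a non-repelling fixed point in $\partial \Fix \Phi$.
This point differs from $P$, and (2) follows.
\end{proof}


\section{Trees associated to homomorphisms}\label{sec-tree}

\subsection{Adapted trees}

\begin{defn}
Let $\rho \colon L\to \Out(G)$ be a homomorphism.
A free splitting $S$ is {\it adapted} to $\rho$ if
\begin{itemize}
\item the representatives of elements of $\rho(L)$ preserve $S$ and each $G$-orbit of oriented edges; and
\item for each vertex $v$, there is a lift $\rho_v$ whose values fix $v$ and fix $G_v$ pointwise.
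\end{itemize}
We call $\rho$ {\it twisting} if $\rho|L^{(r)}$ has an adapted tree for some $r$.
\end{defn}

Let $S$ be adapted to $\rho$.
We choose the lifts so that $\rho_{gv}=\ad_g\rho_v\ad_g^{-1}$.
For an oriented edge $e$ with origin $v$, there is a unique lift $\rho_e$ fixing $e$.
We have
\[\rho_e(a)=\ad_{j_e(a)}\rho_v(a)\qquad (a\in L)\]
for a homomorphism $j_e\colon L\to G_v$, and $j_{ge}=\ad_g\circ j_e$.
For a large homomorphism $j$, we define $U(j)=U_\rho(j)$ as the union of the sets $U_e$ with $j_e=j$.
These edges have a common origin and lie in distinct orbits.
Hence $U(j)$ is a proper clopen subset of $\partial G$.

\begin{lem}\label{lem-intrinsic}
The set $U(j)$ does not depend on the adapted tree.
\end{lem}

\begin{proof}
If no lift of $\rho$ fixes $j(L)$ pointwise, then $U(j)$ is empty for every adapted tree.
Otherwise there is exactly one such lift $\mu$.
Let $V$ be the subgroup fixed by all its values, and let $\nu$ be the lift $a\mapsto \ad_{j(a)}\mu(a)$.
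We claim that $U(j)$ consists of the points whose $\nu(L)$-orbit has closure disjoint from $\partial V$.

Suppose that some $j(a)$ is hyperbolic on $S$.
Then $U(j)$ is empty.
Since $j(L)$ is non-abelian, it contains a hyperbolic element with a different axis.
The group $\mu(L)$ commutes with both elements, and so fixes the axis of $j(a)$ pointwise.
Thus $\nu(a)$ translates along this axis, and each orbit closure contains one of its ends, which lie in $\partial V$.

Otherwise $j(L)$ fixes a unique vertex $v$.
We then have $\mu=\rho_v$ and $G_v\subset V$.
Let $e$ have origin $v$.
If $j_e=j$, then $U_e$ is closed and $\nu(L)$-invariant.
It misses $\partial V$ because $\mu(L)$ fixes the convex hull of $Vv$ and does not fix $e$.
If $j_e(a)\neq j(a)$ for some $a$, then the edges $\nu(a)^ie=j(a)^ij_e(a)^{-i}e$ are pairwise distinct, so the orbit of any point of $U_e$ accumulates on $\partial G_v$.
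The claim follows.
\end{proof}

For a twisting $\rho$, we may therefore define
\[\cJ(\rho)=\{\, j\mid U(j)\neq \emptyset \,\},\qquad \cT(\rho)=\{\, U(j)\mid j\in \cJ(\rho)\,\},\]
using $\rho|L^{(r)}$ for any large $r$.
Both are $G$-sets with finitely many orbits.
They are natural with respect to automorphisms of $G$ and isomorphisms of $L$.
A tree adapted to $\rho$ is also adapted to the restriction of $\rho$ to any subgroup $M$.
We thus obtain the following {\it restriction rule}: the set $\cJ(\rho|M)$ consists of those restrictions of elements of $\cJ(\rho)$ that are large, and $U_{\rho|M}(i)$ is the union of the sets $U_\rho(j)$ with $j$ restricting to $i$.

\subsection{Reduced trees}

An adapted tree is {\it reduced} if for each edge, $j_e$ is large for one orientation and trivial for the other, and if distinct oriented edges never carry the same large homomorphism.
Its edges then correspond to the elements of $\cJ(\rho)$, and it remains reduced for each $\rho|L^{(r)}$.
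A {\it turn} is a pair of distinct oriented edges with a common origin.

\begin{lem}\label{lem-reduced}
If $\rho$ has an adapted tree, then $\rho|L^{(1)}$ has a reduced one.
A reduced tree has the following properties:
\begin{enumerate}
\item It has at most $6m$ orbits of edges.
\item Any segment of three edges contains a turn $(e, e')$ with $j_e\neq j_{e'}$.
\item Distinct vertices $v$, $v'$ satisfy $\rho_v\neq \rho_{v'}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $L^{(1)}$, each $j_e$ is large or trivial.
Subdivide each edge, and then collapse all edges both of whose orientations carry the trivial homomorphism.
As long as two oriented edges carry the same large homomorphism, fold them equivariantly.
They have a common origin and lie in distinct orbits, so edge stabilizers remain trivial and the number of orbits drops.
These operations identify only vertices having the same lift $\mu$.
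If $v$ and $gv$ both have the lift $\mu$, then $\mu$ fixes $g$.
The tree therefore remains adapted, and its minimal subtree is reduced.

In a reduced tree each edge has an end of infinite valence, so vertices of valence two are not adjacent.
This gives (1).
For (2), take the turn containing the large orientation of the middle edge.
For (3), suppose $\rho_v=\rho_{v'}$.
This lift equals $\rho_e$ for each edge $e$ of the segment $[v, v']$.
The first edge then carries the trivial homomorphism at $v$, and so carries a large one at its other end $u$.
Hence $u\neq v'$, and the second edge carries the same large homomorphism at $u$, which is impossible.
\end{proof}

\subsection{Commuting homomorphisms}

\begin{prop}\label{prop-exist}
Let $K$ be a countable group and $\rho \colon K\times K\to \Out(G)$ a homomorphism whose values are UPG.
If $\cR(\rho(a))$ is empty for each $a$ in either factor, then $\rho$ is twisting.
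\end{prop}

\begin{proof}
We first assume that $K$ is finitely generated, and show by induction on $m$ that $\rho|(K\times K)^{(m)}$ has a reduced tree.
Let $S$ be given by (F3), and put $L=K^{(m-1)}$.
Let $V$ be a non-abelian vertex group of $S$.
The induced homomorphism into $\Out(V)$ satisfies the same hypotheses, so its restriction to $L\times L$ has a reduced tree $T$.
Fix an edge of $S$ at the vertex of $V$, and let $\lambda$ be the lift of $\rho$ fixing that edge.
Then $\lambda(L\times L)$ preserves $V$ and acts on $T$.
We claim that it fixes a vertex of $T$.

Suppose that $\lambda(a)$ is hyperbolic on $T$ for some $a\in L\times 1$, with axis $\ell$, forward end $P$ and backward end $P'$.
By Lemma \ref{lem-index}, or trivially in rank one, $\lambda(a)$ has a non-repelling fixed point in the boundary of the group at the other end of the chosen edge of $S$.
As $\cR(\rho(a))$ is empty, the point $P\in \partial V$ is not attracting.
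Being the forward end, it is not repelling, so it is singular.
Hence $\lambda(a)$ fixes some $1\neq g\in V$, and $g$ translates along $\ell$.
A representative of $\rho(a^p)$ with $p\neq 0$ therefore fixes $\ell$ pointwise.
By uniqueness of roots, we obtain
\begin{equation}\label{eq-turn}
j_e(a)=j_{e'}(a)\quad \text{for each turn $(e, e')$ in the axis of $\lambda(a)$.}
\end{equation}

Fix a turn $(e, e')$ in $\ell$, and let $b\in L\times 1$.
If $\lambda(b)P\neq P'$, then for large $p$, the element $\lambda(a^pba^p)$ is hyperbolic and its axis contains this turn.
Applying \eqref{eq-turn} to $a$ and to $a^pba^p$, we get $j_e(b)=j_{e'}(b)$.
If $\lambda(b)P=P'$, then $\lambda(b^2)P\neq P'$, and the same equality follows by taking square roots.
The group $\lambda(1\times L)$ acts on $\ell$ by translations, so $\lambda(1\times L^{(1)})$ fixes $\ell$ pointwise.
Thus $j_e$ and $j_{e'}$ agree on $(L\times L)^{(1)}$ and are equal.
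Since this holds for every turn in $\ell$, it contradicts Lemma \ref{lem-reduced} (2).

By symmetry, the elements of both factors are elliptic on $T$, and so are their products.
If $\lambda(L\times L)$ fixed no vertex, then it would fix an end, and each finitely generated subgroup would fix a ray.
Choose a finitely generated $M<L\times L$ on which all large $j_e$ remain large.
Among the finitely many orbit representatives, each pair $j_e$, $j_{e'}$ of large ones admits at most one $g$ with $j_e=\ad_g\circ j_{e'}$ on $M$.
After enlarging $M$, distinct $j_e$ therefore have distinct restrictions to $M$.
By Lemma \ref{lem-reduced} (2), $\lambda(M)$ then fixes no segment of three edges.
The claim is proved.

We now replace each vertex of $S$ having a non-abelian stabilizer by its tree $T$, and attach each edge of $S$ equivariantly at a vertex given by the claim.
The minimal subtree of the result is adapted to $\rho|L\times L$.
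Lemma \ref{lem-reduced} completes the induction.

In general, write $K$ as an increasing union of finitely generated groups $K_i$, and put $L_i=(K_i\times K_i)^{(m)}$.
By the restriction rule, the number of $G$-orbits in $\cJ(\rho|L_i)$ is non-decreasing, and it is at most $6m$.
Once it is constant, restriction gives bijections between these free $G$-sets, so $\cT(\rho|L_i)$ is constant.
The members of this family and their complements are the sets $U_e$ of a reduced tree.
Hence one tree is adapted to $\rho|L_i$ for all large $i$.
At a vertex with non-abelian stabilizer, the lifts are compatible by uniqueness.
At any other vertex, we may use the lift fixing an incident edge.
The tree is thus adapted to the restriction of $\rho$ to $\bigcup L_i=(K\times K)^{(m)}$.
\end{proof}

\begin{lem}\label{lem-pair}
Let $\rho \colon K\times K\to \Out(G)$ be twisting.
Let $\rho_1, \rho_2, \rho_3\colon K\to \Out(G)$ be its restrictions to the two factors and to the diagonal.
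\begin{enumerate}
\item For each large $j$, we have $U_{\rho_3}(j)=U_{\rho_1}(j)\sqcup U_{\rho_2}(j)$.
In particular, $\cJ(\rho_3)=\cJ(\rho_1)\cup \cJ(\rho_2)$.
\item The families $\cT(\rho_1)$ and $\cT(\rho_2)$ have no common member, and any two members of their union are nested.
\end{enumerate}
\end{lem}

\begin{proof}
Take a tree adapted to $\rho|(K\times K)^{(r)}$.
Under each $j_e$, the two factors have commuting images.
After increasing $r$, each $j_e$ is thus either trivial, or large on one factor and trivial on the other.
This gives (1).

Each member of $\cT(\rho_1)$ or $\cT(\rho_2)$ is the union of the $U_e$ over a set of edges with a common origin, and these sets of edges are pairwise disjoint.
Let $U$, $U'$ come from two of these sets, with origins $v$, $v'$.
If $v=v'$, then $U$ and $U'$ are disjoint.
Otherwise, let $e$ and $e'$ be the first edges of $[v, v']$ and $[v', v]$, so that $U_e\cup U_{e'}=\partial G$.
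One of $U$, $U^c$ misses $U_e$, and one of $U'$, $(U')^c$ misses $U_{e'}$.
Hence $U$ and $U'$ are nested.
If $U=U'$, then this set misses the non-empty sets $\partial G_{v'}\subset U_e$ and $\partial G_v\subset U_{e'}$.
It then misses both $U_e$ and $U_{e'}$, which is absurd.
\end{proof}


\section{Images of transvections}\label{sec-image}

From here to the end of Section \ref{sec-cayley}, we put $F=F_n$ and let $N$, $\Gamma$ and $f$ be as in Theorem \ref{thm-main}.
As $\Gamma$ is infinite, we have $m\geq 2$.
We replace $N$ by the subgroup generated by a suitable fixed power of all its elements.
We may thus assume that $N\subset \Gamma$ and that $f(N)$ acts trivially on $H_1(G;\Z/3)$.

We regard a basis $X$ of $F$ as a set of $2n$ {\it letters}, closed under inversion.
For $t\in X$, let $A_{X, t}$ be the subgroup generated by $X\setminus \{ t^{\pm 1}\}$.
For $b\in A_{X, t}$, let $\tau_{X, t}(b)$ be the automorphism fixing $A_{X, t}$ pointwise and sending $t$ to $b^{-1}t$.
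The map $\tau_{X, t}$ is a homomorphism, and it depends only on $A_{X, t}$ and the coset $tA_{X, t}$.
For letters $y$, $z$ with $z\neq y^{\pm 1}$, the {\it Nielsen move} $X[y, z]$ is the basis obtained by replacing $z^{\pm 1}$ with $(y^{-1}z)^{\pm 1}$.
For $b\in A_{X, y}\cap A_{X, z}$, we have
\begin{equation}\label{eq-sum}
\tau_{X[y, z], y}(b)=\tau_{X, y}(b)\tau_{X, z}(b)=\tau_{X[z, y], z}(b).
\end{equation}

Let $B$ be a proper free factor of $F$.
A {\it $B$-pair} $(X, t)$ consists of a basis $X$ containing a basis of $B$, and a letter $t\notin B$.
Let $K_B$ be the group of all $b\in B$ such that the class of $\tau_{X, t}(b)$ lies in $N$.
Since $N$ is normal, $K_B$ is independent of the $B$-pair, and $K_{\alpha(B)}=\alpha(K_B)$ for $\alpha \in \Aut(F)$.
In particular, $K_B$ is characteristic in $B$.
It is non-trivial, and hence non-abelian, when $\rk B\geq k$.
For a free factor $C$ of $B$, we have $K_C=K_B\cap C$.
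We put
\[\rho_{X, t}^B\colon K_B\to \Out(G),\qquad \rho_{X, t}^B(b)=f([\tau_{X, t}(b)]).\]
For distinct letters of $X$ outside $B$, these homomorphisms have commuting images.
In the rest of this section, we fix $B$ with $k\leq \rk B\leq n-k$ and omit the superscript.

\begin{lem}\label{lem-recur}
Let $d$ be a real-valued function on $B$-pairs such that $d(X, t)$ depends only on the $\Out(G)$-conjugacy class of $\rho_{X, t}$.
Suppose that
\[d(X[y, z], y)\geq \max \{ d(X, y), d(X, z)\}\]
for all $B$-pairs $(X, y)$, $(X, z)$ with $z\neq y^{\pm 1}$.
Then these three values are always equal.
\end{lem}

\begin{proof}
Let $(X, y)$ be a $B$-pair, and let $D$ be generated by the letters of $X$ outside $B$.
For $v\in D$, let $\theta_v$ be the automorphism which is the identity on $B$ and is $\ad_v$ on $D$.
For each letter $z\neq y^{-1}$ in $D$, we claim that
\begin{equation}\label{eq-down}
d(\theta_yX, \theta_yz)\leq d(X, y).
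\end{equation}
If $z\neq y$, let $X_0$ be obtained from $X$ by replacing $z$ with $yz$.
Then $X=X_0[y, yz]$ and $\tau_{\theta_yX, \theta_yz}=\tau_{X_0, yz}$, so \eqref{eq-down} reads $d(X_0, yz)\leq d(X_0[y, yz], y)$.
If $z=y$, note that $X$ is obtained from $\theta_yX$ by a sequence of moves of the form $[y, \,\cdot \,]$, since two such moves change $yuy^{-1}$ into $u$.
This proves the claim.

Now let $z\neq y^{\pm 1}$.
Since $\rk D\geq k$, the group $K_D$ is a non-trivial normal subgroup of $D$.
The pairs of ends of the axes of its elements are thus dense in $\partial D\times \partial D$, and so it contains a cyclically reduced word $v=v_1\cdots v_l$ with $v_1=y$ and $v_2=z$.
Put $v_{l+1}=v_1$ and
\[d_i=d(\theta_{v_1\cdots v_i}X, \theta_{v_1\cdots v_i}v_{i+1})\qquad (0\leq i\leq l).\]
Applying \eqref{eq-down} to the bases $\theta_{v_1\cdots v_i}X$, we get $d_0\geq d_1\geq \cdots \geq d_l$.
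On the other hand, $\theta_v=\ad_v\prod_{x\in X\cap B}\tau_{X, x}(v)$ has its outer class in $N$ and fixes $B$ pointwise.
Hence $d_l=d_0$.

We conclude that $d_1=d_0$, that is, $d(X_0, z_0)=d(X_0[y, z_0], y)$ for $z_0=yz$.
Every triple $(X_0, y, z_0)$ arises in this way.
Exchanging $y$ and $z_0$ and using \eqref{eq-sum}, we obtain the other equality.
\end{proof}

\begin{prop}\label{prop-twist}
Let $(X, y)$ and $(X, z)$ be $B$-pairs with $y\neq z$.
The homomorphism $(a, b)\mapsto \rho_{X, y}(a)\rho_{X, z}(b)$ on $K_B\times K_B$ is twisting.
If $z\neq y^{-1}$, then
\[\cJ(\rho_{X, y})=\cJ(\rho_{X, z})=\cJ(\rho_{X[y, z], y})\neq \emptyset.\]
\end{prop}

\begin{proof}
Fix $b\in K_B^{(1)}$, and put $d(X, t)=|\cL(\rho_{X, t}(b))|$.
By \eqref{eq-sum} and Proposition \ref{prop-add} (1), the value of $d$ after a Nielsen move is at least the sum of the two values before it.
Lemma \ref{lem-recur} then forces $d=0$.
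Thus $\rho_{X, t}(b)$ grows polynomially for each $B$-pair.
A product of two commuting polynomially growing elements also grows polynomially.
Indeed, a lamination $\Lambda$ of the product would be fixed by the $q$-th powers of both factors, and $\PF_\Lambda$ would be non-zero on one of them.
By (F2), the homomorphism in the statement has UPG values on $K_B^{(1)}\times K_B^{(1)}$.

The same argument with Proposition \ref{prop-add} (2) shows that $\cR(\rho_{X, t}(b))$ is empty for each $b\in K_B^{(3)}$.
The first assertion now follows from Proposition \ref{prop-exist}.

Finally, let $d(X, t)$ be the number of $G$-orbits in $\cJ(\rho_{X, t})$.
By Lemma \ref{lem-pair} (1), the third set in the statement is the union of the first two.
By Lemma \ref{lem-recur}, all three have the same finite number of orbits, so they are equal.
If they were empty, then a reduced tree would be a point and $\rho_{X, y}$ would vanish on some $K_B^{(r)}$.
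This contradicts injectivity of $f$.
\end{proof}


\section{Independence of the free factor}\label{sec-indep}

Let $B=C\ast C'$ be a free factor of $F$ with $\rk C=\rk C'=k$.
Since $n\geq 3k$, Section \ref{sec-image} applies to each of $B$, $C$ and $C'$.
Let $(X, t)$ be a $B$-pair such that $X$ contains bases of $C$ and $C'$, and put $\cJ=\cJ(\rho_{X, t}^B)$.
Below, $r$ denotes a sufficiently large integer.
We call $j\in \cJ$ {\it $C$-active} if its restriction to $K_C^{(r)}$ is large, and we denote this restriction by $j_C$.
The same notation is used for $C'$.

\begin{lem}
The formula $j\cdot a=j\circ \ad_a$ defines a right action of $B$ on $\cJ$.
\end{lem}

\begin{proof}
Let $X'$ be obtained from $X$ by replacing $t$ with $a^{-1}t$.
Then $\rho_{X', a^{-1}t}^B=\rho_{X, t}^B\circ \ad_a$.
For a letter $s\neq t^{\pm 1}$ outside $B$, we have $\rho_{X', s}^B=\rho_{X, s}^B$.
Proposition \ref{prop-twist}, applied to $X$ and to $X'$, gives $\cJ \circ \ad_a=\cJ$.
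\end{proof}

Fix a letter $x\in C'$.
For $b\in K_C$, the automorphism $\alpha=\tau_{X, x}(b)$ preserves $B$, and $\alpha \tau_{X, t}(a)\alpha^{-1}=\tau_{X, t}(\alpha(a))$ for $a\in B$.
For each representative $\beta$ of $f([\alpha])$, the map $j\mapsto \beta \circ j\circ \alpha^{-1}$ therefore preserves $\cJ$.
This gives an action of $K_C$ on $\cJ/G$, which is trivial on $K_C^{(1)}$ by Lemma \ref{lem-reduced} (1).
Hence each $j\in \cJ$ determines a unique lift $\lambda_j$ of $\rho_{X, x}^C|K_C^{(r)}$ with
\[\lambda_j(b)\circ j=j\circ \tau_{X, x}(b).\]
This lift fixes the image of $j_C$ pointwise.
From $\alpha \circ \ad_u=\ad_{\alpha(u)}\circ \alpha$, we obtain
\begin{equation}\label{eq-lift}
\lambda_{j\cdot x}(b)=\ad_{j(b)}\lambda_j(b),\qquad \lambda_{j\cdot u}=\lambda_j\quad \text{for each letter $u\neq x^{\pm 1}$ in $B$}.
\end{equation}

\begin{lem}\label{lem-free}
If $j\in \cJ$ is $C$-active, then $(j\cdot w)_C\neq j_C$ for each $1\neq w\in C'$.
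Consequently, $j$ is $C'$-active.
\end{lem}

\begin{proof}
Suppose that $(j\cdot w)_C=j_C$ for some $1\neq w\in C'$, and choose such a $w$ of minimal cyclic length.
We conjugate all letters in $C'$ by one element of $C'$ so that $w=w_1\cdots w_l$ becomes cyclically reduced.
This changes neither cyclic lengths in $C'$ nor $\rho_{X, t}^B$.
Put $x=w_1$, and let $T$ be a reduced tree for $\rho_{X, x}^C|K_C^{(r)}$.
By Lemma \ref{lem-reduced} (3), we may identify the vertices of $T$ with their lifts.

Proposition \ref{prop-twist} gives $\cJ(\rho_{X, x}^C)=\cJ(\rho_{X, t}^C)$.
By the restriction rule, each $C$-active $h\in \cJ$ thus determines an oriented edge $e(h)$ of $T$ carrying $h_C$.
Its origin is $\lambda_h$, and its terminus is $\lambda_{h\cdot x}$ by \eqref{eq-lift}.
If $h$ is not $C$-active, then $h_C$ is trivial and $\lambda_{h\cdot x}=\lambda_h$.

Put $j_i=j\cdot w_1\cdots w_i$.
The sequence $\lambda_{j_0},\ldots, \lambda_{j_l}$ is then a walk in $T$.
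At the $i$-th step, it crosses $e(j_{i-1})$ forward if $w_i=x$ and $j_{i-1}$ is $C$-active.
It crosses $e(j_i)$ backward if $w_i=x^{-1}$ and $j_i$ is $C$-active.
Otherwise it does not move.
The walk starts by crossing $e(j)$, and it is closed because $(j_l)_C=j_C$.
It must therefore cross $e(j)$ backward.
We get an index $i$ with $w_i=x^{-1}$ and $(j_i)_C=j_C$.
As $w$ is cyclically reduced, we have $i<l$, and $w_1\cdots w_i$ contradicts the choice of $w$.

If $w\in K_{C'}^{(r)}$ and $j(w)=1$, then $j\cdot w=j$, and so $w=1$.
Thus $j_{C'}$ is injective, and in particular large.
\end{proof}

\begin{lem}\label{lem-agree}
If $j, h\in \cJ$ are $C$-active and $j_C=h_C$, then $j_{C'}=h_{C'}$.
\end{lem}

\begin{proof}
Choose letters $y$, $z$ in $C$ with $z\neq y^{\pm 1}$.
As $z^q$ acts trivially on $\cJ/G$, we have $j\cdot z^q=\ad_g\circ j$ and $h\cdot z^q=\ad_{g'}\circ h$ for some $g, g'\in G$.
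Restricting to $K_C^{(r)}$ gives $g=g'$.
Since $j$ is $C'$-active, Lemma \ref{lem-free} with $C$ and $C'$ exchanged gives $g\neq 1$.

We now form the lifts $\lambda_j$, $\lambda_h$ with $C$ and $C'$ exchanged, using the letter $y$.
They are lifts of $\rho_{X, y}^{C'}|K_{C'}^{(r)}$.
Since $\tau_{X, y}(b)$ commutes with $\ad_{z^q}$, both lifts fix $g$.
They therefore differ by a homomorphism into the cyclic centralizer of $g$, and so agree on $K_{C'}^{(r+1)}$.
The pair $j\cdot y$, $h\cdot y$ also satisfies the hypothesis of the lemma, so $\lambda_{j\cdot y}$ and $\lambda_{h\cdot y}$ agree there as well.
By \eqref{eq-lift}, we have $j(b)=h(b)$ for all $b\in K_{C'}^{(r+1)}$.
\end{proof}

\begin{prop}\label{prop-indep}
Let $X$ be any basis and $t\in X$.
The family $\cT(f\circ \tau_{X, t}|K_C)$ is the same for all free factors $C$ of $A_{X, t}$ of rank $k$.
\end{prop}

\begin{proof}
Given an ordered basis of $A_{X, t}$, let $C$ be generated by its first $k$ elements and $C'$ by the next $k$.
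By the restriction rule, the family for $C$ is determined by the set of $C$-active elements of $\cJ$ and by the relation $j_C=h_C$ on it.
Lemmas \ref{lem-free} and \ref{lem-agree} and their symmetric versions show that $C$ and $C'$ give the same family.
By Nielsen's theorem, any two ordered bases are joined by a sequence of ordered bases in which only one element changes at a time.
Each step leaves $C$ or $C'$ unchanged.
\end{proof}


\section{Construction of the Cayley tree}\label{sec-cayley}

We denote the family in Proposition \ref{prop-indep} by $\cT(X, t)$.
It is non-empty.
If $\alpha$ represents $\gamma \in \Gamma$ and $\beta$ represents $f(\gamma)$, then naturality gives
\begin{equation}\label{eq-natural}
\cT(\alpha X, \alpha t)=\beta \cT(X, t).
\end{equation}
Taking $\gamma=1$, we see that $\cT(X, t)$ is unchanged when $(X, t)$ is conjugated in $F$.
It therefore depends only on $A=A_{X, t}$ and the double coset $AtA$.
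Together with Lemma \ref{lem-pair} and Proposition \ref{prop-twist}, this gives the following properties, where $y, z\in X$ and $z\neq y^{\pm 1}$.

\begin{enumerate}
\item[(T1)] The families $\cT(X, u)$ for $u\in X$ are pairwise disjoint, and any two members of their union $\cW$ are nested.
\item[(T2)] There is a bijection $U\mapsto U'$ from $\cT(X, y)$ onto $\cT(X, z)$ with $U\cap U'=\emptyset$, such that $\cT(X[y, z], y)$ consists of the sets $U\cup U'$.
\item[(T3)] Each letter $u\neq y^{\pm 1}$ of $X$ has the same family as the corresponding letter of $X[y, z]$.
Here $z^{\pm 1}$ corresponds to $(y^{-1}z)^{\pm 1}$.
\end{enumerate}

\begin{lem}\label{lem-compl}
The members of $\cT(X, y^{-1})$ are the complements of those of $\cT(X, y)$.
\end{lem}

\begin{proof}
Choose a letter $z\neq y^{\pm 1}$.
The pairs $(X[y, z], y^{-1})$ and $(X[z, y], z^{-1})$ have the same free factor and double coset, and so the same family $\cT_0$.
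We have
\[X[y, z][y^{-1}, y^{-1}z]=X=X[z, y][z^{-1}, z^{-1}y].\]
Let $Y\in \cT(X, y)$.
By (T2) and (T3), we find $W\in \cT_0$ with $W\sqcup Y\in \cT(X, z^{-1})$, and then $Z\in \cT(X, z)$ with $W\sqcup Z\in \cT(X, y^{-1})$.
By (T1), the sets $Y$, $Z$, $W\cup Y$ and $W\cup Z$ are pairwise nested, and $Y\neq Z$.
If $Y\subsetneq Z$, then $Z$ and $W\cup Y$ would not be nested.
The case $Z\subsetneq Y$ is excluded in the same way.
As $Y\cup Z$ misses $W$, the sets $Y$ and $Z$ are disjoint.
Nestedness of $W\cup Y$ and $W\cup Z$ now gives $W\cup Y\cup Z=\partial G$.
Thus $Y^c=W\cup Z$ lies in $\cT(X, y^{-1})$.
The converse follows by exchanging $y$ and $y^{-1}$.
\end{proof}

\begin{lem}\label{lem-partition}
Each member of $\cW$ belongs to a partition of $\partial G$ into $2n$ members of $\cW$.
\end{lem}

\begin{proof}
Let $U\in \cT(X, y)$.
We pass from $X$ to $y^{-1}Xy$ by $2n-2$ moves of the form $[y, \,\cdot \,]$.
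By (T2) and (T3), each move enlarges $U$ by a disjoint member of $\cW$.
The final set lies in $\cT(y^{-1}Xy, y)=\cT(X, y)$, and its complement lies in $\cW$ by Lemma \ref{lem-compl}.
\end{proof}

The family $\cW$ is nested, closed under complements, and consists of finitely many $G$-orbits of non-empty proper clopen sets.
Since $G$ is a torsion-free convergence group on $\partial G$, it acts freely on $\cW$, and only finitely many members lie between two given ones.
By Dunwoody's construction \cite{dunwoody}, $\cW$ is the set of oriented edges of a $G$-tree $T$.
Complementation reverses edges, and $U\subset U'$ holds exactly when some oriented segment begins with $U'$ and ends with $U$.
We give the members of $\cT(X, u)$ the label $u$.

\begin{prop}\label{prop-cayley}
Each vertex of $T$ is the origin of exactly one edge with each label.
The edges $U$, $U'$ in {\rm (T2)} have the same origin.
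\end{prop}

\begin{proof}
The set $U\cup U'$ lies in $\cT(X[y, z], y)=\cT(X[z, y], z)$.
By (T1) and (T3) for these two bases, it is nested with every member of $\cW$.
The edges $U$ and $U'$ are disjoint and not complementary, so they point away from each other.
If their origins were distinct, then an edge $W$ between them would satisfy $U\subsetneq W$ and $U'\subsetneq W^c$, and would not be nested with $U\cup U'$.
This proves the second assertion.
Using it twice, we see that all $2n$ labels occur at each vertex.

Given an edge $U$, take a partition containing it as in Lemma \ref{lem-partition}.
Let $\Sigma$ be the convex hull of the origins of these $2n$ edges.
They all leave $\Sigma$.
No other edge leaves $\Sigma$, since it would be disjoint from all of them as a subset of $\partial G$.
If $\Sigma$ has $p$ vertices, then at least $2np-2(p-1)$ edges leave it.
Hence $p=1$, and the origin of $U$ has valence $2n$.
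\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-compl} and Proposition \ref{prop-cayley}, a choice of base vertex identifies $T$ with the Cayley tree of $F$ with respect to $X$.
The group $G$ acts on it preserving labels, freely on edges and with finitely many orbits.
We obtain an isomorphism $\iota$ from $G$ onto a finite index subgroup $H$ of $F$.
We identify $G$ with $H$, and $\partial G$ with $\partial F$.

We check that each $U\in \cW$ is the set of ends of $T$ toward which the edge $U$ points.
If $U$ points toward the forward end of $1\neq g\in G$, then the axis of $g$ contains an edge $W$ with $gW\subset W\subset U$.
The attracting point of $g$ in $\partial G$ thus lies in $U$.
The same holds for $U^c$, and attracting points are dense, so the two clopen sets are equal.
Writing $[u]_X$ for the set of infinite reduced words beginning with $u$, we obtain
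\begin{equation}\label{eq-cylinder}
\cT(X, u)=\{\, w[u]_X\mid w\in F\,\}\qquad (u\in X).
\end{equation}

The families on the right also satisfy (T3) and Lemma \ref{lem-compl}, and we have $[y]_{X[y, z]}=[y]_X\cup [z]_X$.
By (T2) and the second assertion of Proposition \ref{prop-cayley}, equality \eqref{eq-cylinder} passes from $X$ to $X[y, z]$, with the same identification of boundaries.
By Nielsen's theorem, it holds for every basis.

Let $\alpha$ represent $\gamma \in \Gamma$, and let $\beta$ represent $f(\gamma)$.
By \eqref{eq-natural} and \eqref{eq-cylinder}, the homeomorphism $\alpha^{-1}\beta$ of $\partial F$ preserves each family $\cT(X, u)$.
It thus induces a label-preserving automorphism of $T$, and so coincides with the action of some $w\in F$.
As $F$ acts faithfully on $\partial F$, we have $\beta(g)=\alpha(wgw^{-1})$ for all $g\in G$.
The representative $\alpha \circ \ad_w$ of $\gamma$ preserves $H$ and restricts to $\beta$.
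\end{proof}


\section{Proof of Theorem \ref{thm-torelli} and Corollary \ref{cor-main}}\label{sec-app}

\begin{proof}[Proof of Theorem \ref{thm-torelli}]
By Theorem \ref{thm-main}, $f$ is induced by a covering with subgroup $H$.
We have to show that $H=F$.
Fix a basis $X$, and let $Y$ be the cover of the rose corresponding to $H$, with vertex set $\Omega=H\backslash F$.
Fix a letter $t$, and put $A=A_{X, t}$.
Let $A_0$ be the kernel of the action of $A$ on $\Omega$.
For $u\in A_0$ and $\omega \in \Omega$, let $u_\omega \in H_1(Y;\Q)$ be the class of the lift of $u$ at $\omega$.
For $\xi=\sum \xi(\omega)\omega \in \Q[\Omega]$, we put $\langle \xi, u\rangle=\sum \xi(\omega)u_\omega$.
This pairing is additive in $u$, and
\begin{equation}\label{eq-comm}
\langle \xi, aua^{-1}u^{-1}\rangle=\langle \xi(a-1), u\rangle \qquad (a\in A).
\end{equation}

We first note that if $\langle \xi, u\rangle=0$ for all $u\in A_0$, then $\xi=0$.
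Put $R=\Q[A/A_0]$, and regard $H_1(A_0;\Q)$ as the left submodule of $R^{n-1}$ formed by the cycles of the Cayley graph of $A/A_0$.
The coordinates of $\langle \xi, u\rangle$ are the products of $\xi$ with the coordinates of $u$.
By Gasch\"utz's theorem \cite{gaschutz}, this submodule is isomorphic to $\Q \oplus R^{n-2}$.
As $R$ is semisimple, it contains an element $(\eta_i)$ with $\sum \eta_ir_i=1$ for some $r_i\in R$.
Then $\xi=\sum \xi \eta_ir_i=0$.

Let $\zeta$ be a cycle in $Y$, and let $\xi(\omega)$ be its coefficient on the $t$-edge leaving $\omega$.
For $b\in A_0$, the automorphism $\tau_{X, t}(b)$ acts trivially on the quotient of $F$ by the normal core of $H$.
Its $p$-th power sends $\zeta$ to $\zeta-p\langle \xi, b\rangle$.
Suppose moreover that $b\in \gamma_{c+1}A$.
Then a positive power $\tau$ of $\tau_{X, t}(b)$ has its class in $\Gamma$, and $f([\tau])$ is represented by $(\ad_w\circ \tau)|H$ for some $w$ normalizing $H$.
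After passing to a further power, we may assume $w\in H$.
Since $f(\Gamma)\subset \IA_m$, we get $\langle \xi, b\rangle=0$.

We apply this to the $c$-fold commutator of $a\in A$ with $u\in A_0$.
By \eqref{eq-comm} and the second paragraph, $\xi(a-1)^c=0$.
As $a$ has finite order on $\Q[\Omega]$, we have $\xi a=\xi$.
Thus $\xi$ is constant on $A$-orbits, for every cycle $\zeta$.

Fix $\omega \in \Omega$, and collapse all edges of $Y$ other than the $t$-edges.
The vertices of the resulting graph are the $A$-orbits.
The $t$-edge leaving $\omega$ lies on a directed closed path, and hence on an embedded directed circuit of this graph.
That circuit lifts to a cycle $\zeta$ for which $\xi(\omega)=1$ and $\xi$ vanishes on the rest of $\omega A$.
Therefore $A$ fixes $\omega$.
Varying $t$, we see that $F$ fixes $\omega$, and so $H=F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
In (1), necessity follows from Theorem \ref{thm-main}.
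Conversely, if $n-1$ divides $m-1$, then a finite index subgroup of $\Out(F_n)$ embeds in $\Out(F_m)$ by \cite[Proposition 2.5]{bv}.

The group $\Aut(F_m)$ embeds in $\Out(F_{m'})$ for every $m'>m$.
Choosing $m'$ with $m'-1$ not divisible by $n-1$, we deduce (2) from (1).

Let $\Gamma$ have finite index in $N$, and let $f\colon \Gamma \to \Gamma$ be an injective homomorphism.
By Theorem \ref{thm-main} with $m=n$, it is a conjugation in $\Out(F_n)$.
Since $N$ is normal, $f(\Gamma)$ and $\Gamma$ have the same index in $N$.
Hence $f(\Gamma)=\Gamma$, which proves (3).
\end{proof}


\begin{thebibliography}{99}

\bibitem{bfh1} M. Bestvina, M. Feighn and M. Handel, The Tits alternative for $\Out(F_n)$ I: Dynamics of exponentially-growing automorphisms, Ann. of Math. (2) {\bf 151} (2000).

\bibitem{bfh2} M. Bestvina, M. Feighn and M. Handel, The Tits alternative for $\Out(F_n)$ II: A Kolchin type theorem, Ann. of Math. (2) {\bf 161} (2005).

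\bibitem{bp} O. Bogopolski and D. Puga, Embedding the outer automorphism group $\Out(F_n)$ of a free group of rank $n$ in the group $\Out(F_m)$ for $m>n$, Algebra Logic {\bf 41} (2002).

\bibitem{bm} T. Brendle and D. Margalit, Commensurations of the Johnson kernel, Geom. Topol. {\bf 8} (2004).

\bibitem{bm-normal} T. Brendle and D. Margalit, Normal subgroups of mapping class groups and the metaconjecture of Ivanov, J. Amer. Math. Soc. {\bf 32} (2019).

\bibitem{bv-survey} M. Bridson and K. Vogtmann, Automorphism groups of free groups, surface groups and free abelian groups, arXiv:math/0507612.

\bibitem{bv} M. Bridson and K. Vogtmann, Abelian covers of graphs and maps between outer automorphism groups of free groups, Math. Ann. {\bf 353} (2012); numbering as in arXiv:1007.2598.

\bibitem{dunwoody} M. J. Dunwoody, Accessibility and groups of cohomological dimension one, Proc. London Math. Soc. (3) {\bf 38} (1979).

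\bibitem{fh} B. Farb and M. Handel, Commensurations of $\Out(F_n)$, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 105} (2007).

\bibitem{fh-abelian} M. Feighn and M. Handel, Abelian subgroups of $\Out(F_n)$, Geom. Topol. {\bf 13} (2009).

\bibitem{gjll} D. Gaboriau, A. Jaeger, G. Levitt and M. Lustig, An index for counting fixed points of automorphisms of free groups, Duke Math. J. {\bf 93} (1998).

\bibitem{gaschutz} W. Gasch\"utz, \"Uber modulare Darstellungen endlicher Gruppen, die von freien Gruppen induziert werden, Math. Z. {\bf 60} (1954).

\bibitem{gersten} S. M. Gersten, Fixed points of automorphisms of free groups, Adv. Math. {\bf 64} (1987).

\bibitem{hhw} S. Hensel, C. Horbez and R. D. Wade, Rigidity of the Torelli subgroup in $\Out(F_N)$, arXiv:1910.10189.

\bibitem{hw} C. Horbez and R. D. Wade, Commensurations of subgroups of $\Out(F_N)$, Trans. Amer. Math. Soc. {\bf 373} (2020).

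\bibitem{jwz} B. Jiang, S. Wang and Q. Zhang, Bounds for fixed points and fixed subgroups on surfaces and graphs, Algebr. Geom. Topol. {\bf 11} (2011).

\bibitem{kida} Y. Kida, Injections of the complex of separating curves into the Torelli complex, arXiv:0911.3926.

\bibitem{kielak} D. Kielak, Outer automorphism groups of free groups: linear and free representations, J. London Math. Soc. (2) {\bf 87} (2013).

\bibitem{levitt} G. Levitt, Counting growth types of automorphisms of free groups, Geom. Funct. Anal. {\bf 19} (2009).

\end{thebibliography}

\end{document}
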